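\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\inv{^{-1}}
\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\R{\mathbb R}
\newcommand\fk{\mathfrak k}
\newcommand\fp{\mathfrak p}
\newcommand\fa{\mathfrak a}
\newcommand\cM{\mathcal M}
\newcommand\loc{\mathrm{loc}}
\newcommand\Einf{E_{\mathrm{inf}}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CAT}{CAT}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Cocycle superrigidity without integrability}
\author{Claude}
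\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove cocycle superrigidity for semisimple Lie groups with property
$(T)$ and no compact factors, and for all of their lattices, with no
integrability assumption on the cocycle. The target may be any
algebraic group over any local field. This removes the $L^2$ hypothesis
from a theorem of Fisher and Hitchman. It follows that lattices in
$Sp(1,n)$, $n\geq2$, and $F_4^{-20}$ are measure equivalence rigid.

The main step is to show that every cocycle is cohomologous to a square
integrable one. For this we study harmonic maps into a warped product
over the target, chosen according to the tail of the cocycle. A
\L ojasiewicz inequality then produces totally geodesic maps without
any reductivity assumption.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a semisimple Lie group and let $\alpha$ be a measurable
cocycle over an ergodic, probability preserving action of $G$ or of a
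lattice in $G$. Cocycle superrigidity is the assertion that, after a
measurable change of coordinates, $\alpha$ differs from a representation
of $G$ by a compact valued cocycle. Zimmer proved this when $G$ has
higher rank and the algebraic hull of $\alpha$ is semisimple
\cite{Z1,Z2}. For general algebraic targets in characteristic zero it is
due to Fisher and Margulis \cite{FM}, following \cite{Z3}. They assume
that $\log^+\|\alpha\|$ is integrable.

The rank one groups $Sp(1,n)$, $n\geq2$, and $F_4^{-20}$ have been
approached through harmonic maps. Corlette \cite{Co} and Gromov--Schoen
\cite{GS} proved superrigidity for representations of their lattices;
see also \cite{BDM}. Corlette--Zimmer \cite{CZ} and Korevaar--Schoen
\cite{KS3} treated cocycles under extra hypotheses. Fisher and Hitchman
\cite{FH} then announced, with an outline of the proof, superrigidity
for all groups with property $(T)$, for real algebraic targets and
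cocycles with $\log^+\|\alpha\|\in L^2$.

The $L^2$ condition is what provides a map of finite energy. It is a
real restriction, since the cocycles that come from measure equivalence
carry no a priori bounds. Bader, Furman and Sauer used \cite{FH} to prove
rigidity for $L^2$ measure equivalence, and raised the possibility that
the condition could be removed \cite[\S1.1]{BFS}.

In this paper we remove it, and we also allow targets over
non-Archimedean local fields of any characteristic. In higher rank our
argument removes the integrability hypothesis of \cite{FM} for real
groups $G$. We do not use the results of \cite{FH} or any earlier
cocycle superrigidity theorem. The geometric results are stated in
subsection \ref{ss:harmonic}, the superrigidity theorems in subsection
\ref{ss:csr}, and an application in subsection \ref{ss:apps}. Section
\ref{s:proofs} contains the proofs.

Throughout, $G$ is the group of real points of a connected, simply
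connected, semisimple algebraic group, and $G$ has property $(T)$ and no
compact factors. Thus each simple factor has real rank at least two or
is $Sp(1,n)$, $n\geq 2$, or $F_4^{-20}$. As in \cite{FM}, simple
connectivity ensures that the representations we find are defined on
$G$ rather than on a cover. The letter $D$ denotes $G$ or any lattice in
$G$, and $D$ acts ergodically on a standard probability space $(S,\mu)$,
preserving $\mu$. A \emph{cocycle} is a Borel map $\alpha:D\times S\to H$
with $\alpha(g_1g_2,s)=\alpha(g_1,g_2s)\alpha(g_2,s)$ for all $g_1,g_2$
and almost every $s$. It is \emph{cohomologous} to the cocycles
$\varphi(gs)\inv\alpha(g,s)\varphi(s)$, where $\varphi:S\to H$ is measurable.

\subsection{Harmonic map results}\label{ss:harmonic}

Let $X=G/K$ be the symmetric space of $G$ with the Killing metric, and
let $o=eK$. By a \emph{building} we mean a locally finite Euclidean
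building with its $\CAT(0)$ metric. Given a cocycle
$\alpha:D\times S\to\Isom(N)$, we call a measurable map $u:X\times S\to N$
\emph{equivariant} if $u(gx,gs)=\alpha(g,s)u(x,s)$ almost everywhere for
each $g\in D$. We write $u^s=u(\cdot,s)$.

\begin{theorem}\label{t:existence}
Let $N$ be a simply connected symmetric space of non-positive curvature,
or a building, and let $\alpha:D\times S\to\Isom(N)$ be any cocycle. Then
there is an equivariant map $u:X\times S\to N$ such that almost every
$u^s$ is totally geodesic. If $N$ is a building, the maps $u^s$ can be
taken constant.
\end{theorem}

There is no hypothesis on fixed points at infinity, and lattices need not
be cocompact. The key step is the following.

\begin{theorem}\label{t:integrable}
Let $D=\G$ be a torsion free cocompact lattice. Let $N$ be a Hadamard
manifold with non-positive curvature operator, or a building. For every
cocycle $\alpha:\G\times S\to\Isom(N)$ there is a measurable
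$\phi:S\to N$ such that
\[
\int_S d\bigl(\phi(\g s),\alpha(\g,s)\phi(s)\bigr)^2\,d\mu(s)<\infty
\qquad\text{for all }\g\in\G .
\]
\end{theorem}

The proof replaces $N$ by a warped product $\R\times_fN$, where $f$ is
convex and decays very quickly at $-\infty$. Distant points of $N$ can
then be joined cheaply by descending in the $\R$ direction, so the
cocycle has small energy for the new target. The curvature operator is
still non-positive. A Bochner formula and property $(T)$ show that a
nearly harmonic map has nearly constant energy density, and this forces
it to use the shortcuts very rarely. Projecting back to $N$ improves the
tail of the cocycle, and we iterate.

The warped product is a non-linear substitute for the Gaussian kernel in
the Delorme--Guichardet theorem. Its energy resembles the functional of
Ambrosio and Tortorelli \cite{AT}. When $N$ is a line or a tree, Theorem
\ref{t:existence} was known from property $(T)$ alone; see
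\cite{Z2} and \cite{AS}.

\subsection{Cocycle superrigidity results}\label{ss:csr}

\begin{theorem}\label{t:real}
Let $H$ be the group of real points of a linear algebraic group and let
$\alpha:D\times S\to H$ be any cocycle. Then there are a continuous
homomorphism $\pi:G\to H$, a compact subgroup $Z<H$ centralizing
$\pi(G)$, and a cocycle $c:D\times S\to Z$, such that $\alpha$ is
cohomologous to $\pi(g)c(g,s)$.
\end{theorem}

\begin{theorem}\label{t:nonarch}
Let $k$ be a non-Archimedean local field of any characteristic and let
$H$ be a closed subgroup of $GL_n(k)$. Every cocycle $D\times S\to H$ is
cohomologous to one with values in a compact subgroup of $H$.
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Complex targets are covered by restriction of scalars.
\item Property $(T)$ is necessary. Without it, $G$ has an affine
isometric action on a Hilbert space with unbounded orbits. The Gaussian
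construction turns this into a cocycle with values in $\R$, over an
ergodic action, which is not a coboundary.
\item The paper \cite{FM} also allows $G$ to have $p$-adic factors. We do
not treat such groups $G$.
\end{enumerate}

\subsection{Some applications}\label{ss:apps}

We use the terminology of \cite[\S1.2]{BFS}. Two countable groups are
\emph{measure equivalent} if they have commuting measure preserving
actions on a non-trivial Lebesgue space, each with a fundamental domain
of finite measure. Such a space is a \emph{coupling}, and the notion
extends to unimodular locally compact groups. A group $L$ is \emph{taut}
if every coupling of $L$ with itself has a unique $L\times L$ equivariant
measurable map to $L$.

\begin{corollary}\label{c:me}
Let $L$ be the isometry group of quaternionic hyperbolic $n$-space,
$n\geq2$, or of the Cayley hyperbolic plane. Then $L$ is taut. A
countable group is measure equivalent to a lattice in $L$ if and only if
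its quotient by some finite normal subgroup is isomorphic to a lattice
in $L$.
\end{corollary}

In higher rank this is Furman's theorem \cite{Fu}. For these groups $L$
it was known for $L^2$ couplings \cite{BFS}.

\begin{proof}
Here $L=\operatorname{Aut}(\mathfrak g)$ is the adjoint group of
$G=Sp(1,n)$ or $F_4^{-20}$. A self-coupling has the form $L\times S$,
with the first copy of $L$ acting by
$g(h,s)=(h\alpha(g,s)\inv,gs)$ for a cocycle $\alpha$. Since $L$ is simple
and center free, the coupling is taut exactly when $\alpha$ is
cohomologous to the identity homomorphism \cite[\S1.2]{BFS}. This can be
checked on ergodic components \cite{FMW}, which are again couplings.

Apply Theorem \ref{t:real} to the pullback of $\alpha$ to $G$. If $\pi$
were trivial, the first copy of $L$ would preserve a set of finite
positive measure. This is impossible, since it also acts by translations
on a product $L\times S'$. So $\pi$ is onto, $Z$ is trivial, and $\pi$
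induces an automorphism of $L$, which is inner. Hence $L$ is taut.

By \cite[\S2]{BFS}, a group measure equivalent to a taut group maps, with
compact kernel, onto a closed subgroup of finite covolume in it. For a
countable group the kernel is finite and the image is a lattice. The
converse is standard.
\end{proof}

\section{Proofs}\label{s:proofs}

We first derive the superrigidity theorems from Theorem
\ref{t:existence} and reduce that theorem to cocompact lattices.
Subsections \ref{ss:bochner} and \ref{ss:cylinder} set up the analysis.
Theorem \ref{t:integrable} is proved in subsection \ref{ss:integrable},
and Theorem \ref{t:existence} in subsection \ref{ss:convergence}. We write
$\mathfrak g=\fk\oplus\fp$ for the Cartan decomposition.

\subsection{From totally geodesic maps to cocycles}

The translation in this subsection is close to the one in \cite{CZ,FH}.

\begin{proof}[Proof of Theorem \ref{t:nonarch}]
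Embed $GL_n(k)$ in $SL_{n+1}(k)$. Then $H$ acts properly on the
Bruhat--Tits building $N$ of $SL_{n+1}(k)$. Theorem \ref{t:existence}
gives $\phi:S\to N$ with $\phi(gs)=\alpha(g,s)\phi(s)$. The quotient
$H\backslash N$ is Hausdorff, so by ergodicity $\phi(s)=\varphi(s)y$ for
one point $y$ and a measurable $\varphi:S\to H$. The cocycle
$\varphi(gs)\inv\alpha(g,s)\varphi(s)$ lies in the compact stabilizer of $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:real}]
Suppose first that $H=GL_n(\R)$, and let $N=H/O(n)$. Let $v:X\to N$ be
totally geodesic. Its differential at $o$ is a linear map $\omega$ from
$\fp$ to the matrices that are self-adjoint for the inner product $v(o)$.
It intertwines the curvature tensors, so
$\omega([[x,y],z])=[[\omega x,\omega y],\omega z]$.

If $\sum[x_i,y_i]=0$, then $A=\sum[\omega x_i,\omega y_i]$ commutes with
$\omega(\fp)$. Hence $\tr A^2=0$, and $A=0$ because $A$ is skew-adjoint.
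Since $\fk=[\fp,\fp]$, the rule $[x,y]\mapsto[\omega x,\omega y]$ extends
$\omega$ to a representation of $\mathfrak g$. This integrates to
$\pi_v:G\to H$, and $v(gx)=\pi_v(g)v(x)$. In particular $v\circ g\inv$ lies
in the $H$ orbit of $v$. The stabilizer of $v$ in $H$ is compact. It
centralizes $\omega(\fp)$, and therefore $\pi_v(G)$.

The group $H$ acts properly on the space of totally geodesic maps. For
$u$ as in Theorem \ref{t:existence}, the $H$ orbit of $u^s$ is a $D$
invariant function of $s$. So $u^s=\varphi(s)v$ for a single $v$. Put
$\pi=\pi_v$ and let $Z$ be the stabilizer of $v$. Equivariance reads
$\varphi(gs)v=\alpha(g,s)\varphi(s)\pi(g)\inv v$. Thus
\[
\varphi(gs)\inv\alpha(g,s)\varphi(s)=\pi(g)c(g,s),\qquad c(g,s)\in Z,
\]
and $c$ is a cocycle because $Z$ centralizes $\pi(G)$.

Now let $H<GL_n(\R)$ be algebraic, and take $\varphi,\pi,c,Z$ as above in
$GL_n(\R)$. By Chevalley's theorem, $GL_n(\R)/H$ embeds equivariantly in a
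projective space. The map $\xi(s)=\varphi(s)\inv H$ satisfies
$\xi(gs)=\pi(g)c(g,s)\xi(s)$. Hence the average of $\xi_*\mu$ over $Z$ is
$\pi(D)$ invariant, and a further average over $G/D$ is $\pi(G)$
invariant. By Poincar\'e recurrence, a probability measure on projective
space that is invariant under a unipotent flow is carried by the fixed
points of the flow. As $G$ is generated by unipotent flows, $\xi(s)$ is
fixed by $\pi(G)$ for almost every $s$.

Thus $\xi(gs)=c(g,s)\xi(s)$, and ergodicity gives $\xi(s)=z(s)g_0H$ with
$z:S\to Z$ measurable. The map $\varphi(s)z(s)g_0$ takes values in $H$. It
conjugates $\alpha$ to the product of the homomorphism $g_0\inv\pi g_0$,
whose image is in $H$, and a cocycle with values in $H\cap g_0\inv Zg_0$.
\end{proof}

\subsection{Reduction to cocompact lattices}

By theorems of Borel and Selberg, $G$ has a torsion free cocompact
lattice $\G$. Let $\mathcal T$ be the space of totally geodesic maps
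$X\to N$, or of constant maps if $N$ is a building.

\begin{lemma}\label{l:reduction}
If Theorem \ref{t:existence} holds for $\G$, it holds for every $D$.
\end{lemma}

\begin{proof}
Let $D=G$. The action of $G$ on $G/\G$ is weakly mixing, since $G$ has no
non-trivial finite dimensional unitary representations. So $G$ is ergodic
on $(G/\G)^j\times S$ for $j=1,2$, and in particular $\G$ is ergodic on
$S$. Let $u$ be the $\G$ equivariant map given by the theorem, and put
\[
U(x,g\G,s)=\alpha(g,g\inv s)\,u(g\inv x,g\inv s).
\]
This is well defined almost everywhere and is $G$ equivariant.

For $z=(y,y',s)\in(G/\G)^2\times S$, let
$F(x,z)=d(U(x,y,s),U(x,y',s))$. This function is convex in $x$ and is
$G$ invariant. If $a\in\exp\fp$, then $F(a^jo,z)=F(o,a^{-j}z)$. By
recurrence, this convex sequence has finite lower limit as $j\to\infty$
and as $j\to-\infty$, so it is constant. Since $\exp\fp$ generates $G$,
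ergodicity shows that $F$ is almost everywhere constant. The constant is
zero, because two independent samples of a probability measure on a
separable metric space are arbitrarily close with positive probability.
So $U$ does not depend on $y$, which proves the theorem for $G$.

If $D$ is any lattice, apply this to the induced action on
$(G\times S)/D$ and the induced cocycle. We get
$U:G\times S\to\mathcal T$ with $U(g'g,s)=U(g,s)\circ g'^{-1}$ for
$g'\in G$ and $U(g\g\inv,\g s)=\alpha(\g,s)U(g,s)$ for $\g\in D$. Then
$u^s=U(g,s)\circ g$ is essentially independent of $g$ and is $D$ equivariant.
\end{proof}

From now on $D=\G$. We fix a finite symmetric generating set
$\Sigma$ of $\G$ containing the identity.

\subsection{A Bochner inequality}\label{ss:bochner}

We consider three kinds of target $Y$:
\begin{itemize}
\item[(a)] a Hadamard manifold with non-positive curvature operator;
\item[(b)] a building;
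\item[(c)] a warped product $\R\times_fN$, with metric
$dh^2+f(h)^2ds_N^2$, where $N$ is a building and $f$ is smooth, positive
and convex.
\end{itemize}
All are complete $\CAT(0)$ spaces; for (c) see \cite{AB}. Symmetric spaces
of non-positive curvature are of type (a). If $N$ is of type (a), so is
$\R\times_fN$. Indeed its curvature operator is $-f''/f$ on
$\partial_h\wedge TN$ and $f^{-2}(\mathcal R^N-f'^2)$ on $\Lambda^2TN$.

We use the following facts on maps from a Riemannian domain to a complete
$\CAT(0)$ space \cite[\S\S1--2]{KS1}. A $W^{1,2}$ map $u$ has an integrable
pullback tensor $\Pi_u$, and $|du|^2=\tr\Pi_u$. Energy is lower
semicontinuous under $L^2$ convergence. The midpoint $w$ of two maps
$u,u'$ satisfies
\begin{equation}\label{e:mid}
\tfrac12|\nabla d(u,u')|^2\le|du|^2+|du'|^2-2|dw|^2 .
\end{equation}
The Dirichlet problem on a ball has a unique solution. A harmonic, that
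is locally minimizing, map is locally Lipschitz. Its Lipschitz constant on
a compact set is at most a constant times the square root of its energy
on a neighborhood, \emph{with a constant independent of the target}. If
the target is a manifold, harmonic maps are smooth.

Our domain will be $\hat X=X\times\R$, with last coordinate $t$. Its
holonomy algebra is $\fk\subset\mathfrak{so}(V)$, where $V=\fp\oplus\R$.
Give $\mathfrak{so}(V)$ the norm $|A|^2=-\frac12\tr A^2$, and define a
parallel tensor $Q_{ijkl}=\sum_AA_{ij}A_{kl}$, where $A$ runs over an
orthonormal basis of $\fk^\perp$. For symmetric tensors $B,B'$ set
$q(B,B')=Q_{ijkl}B_{il}B'_{jk}$, summing over repeated indices. Comparing
with the sum over all of $\mathfrak{so}(V)$ gives
\begin{equation}\label{e:q}
q(B,B')=\langle B,B'\rangle-\tr B\,\tr B'-\sum_{A}\tr(BAB'A),
\end{equation}
where now $A$ runs over an orthonormal basis of $\fk$.

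Bochner formulas built from such tensors are due to Matsushima, Corlette,
Jost--Yau and Mok--Siu--Yeung \cite{Ma,Co,JY,MSY}. We include a proof of
the version that we need.

\begin{lemma}\label{l:algebra}
There is $c_0>0$ with $q(B,B)\geq c_0|B|^2-(\tr B)^2$ for all symmetric $B$.
\end{lemma}

\begin{proof}
The last sum in \eqref{e:q} is $\langle\Theta B,B'\rangle$, where
$\Theta=-\sum A\otimes A$ acts on $V\otimes V$. Let $V_\lambda$ and
$V_{\lambda'}$ be irreducible constituents of $V\otimes\mathbb C$, labelled
by highest weights. Each constituent of $V_\lambda\otimes V_{\lambda'}$ has
highest weight $\lambda+\nu$, with $\nu$ a weight of $V_{\lambda'}$. By the
formula for the Casimir operator, $\Theta$ acts on it by
\[
\langle\lambda,\nu\rangle+\tfrac12\bigl(|\nu+\rho_\fk|^2-|\lambda'+\rho_\fk|^2\bigr)
\le\langle\lambda,\nu\rangle ,
\]
where $\rho_\fk$ is half the sum of the positive roots. So it suffices to
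show that all weights of $V$ have norm less than $1$. An element of a
Cartan subalgebra of $\fk$ rotates orthogonal planes with speeds
$\theta_j$, and its squared norm is $\sum\theta_j^2$. Hence weights have
norm at most $1$, with equality only if some $A\in\fk$ acts on $\fp$ with
rank two.

Such an $A$ lies in one simple factor, so assume $\mathfrak g$ is simple.
Take a unit vector $e_1$ in the image of $A$, a maximal abelian subspace
$\fa\subset\fp$ containing it, and $\fa'=\fa\cap e_1^\perp$. The image of
$A$ is spanned by $e_1$ and $e_2=[A,e_1]$, and $e_2\perp\fa$. So $A$, $e_1$
and $e_2$ all centralize $\fa'$.

Let $\beta$ be a restricted root that does not vanish on $\fa'$. Take
$0\ne x\in\mathfrak g_\beta$ and let $\bar x$ be its image under the Cartan
involution. Then $x-\bar x\in\fp$ is orthogonal to $e_1$ and $e_2$, so $A$
kills it. Since $A$ preserves the weight spaces of $\fa'$, it kills $x$,
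$\bar x$ and $[x,\bar x]$. The last is a non-zero multiple of the coroot
of $\beta$, so $\beta(e_1)=0$. Thus every root is orthogonal or
proportional to $e_1$, and $\mathfrak g$ has real rank one.

For $Sp(1,n)$ the speeds are $x_i\pm y$, $1\le i\le n$. For $F_4^{-20}$
they are the eight numbers $\frac12(x_1\pm x_2\pm x_3\pm x_4)$. In both
cases, as $n\geq2$, each speed is a linear combination of the others. So
$A$ does not exist.
\end{proof}

Let $u$ be a smooth map from an open subset of $\hat X$ to a manifold
with non-positive curvature operator. Write $\omega_i=du(e_i)$ in an
orthonormal frame, $\omega_{ij}=\nabla_i\omega_j=\omega_{ji}$, and
$\tau(u)=\omega_{ii}$. Put $\mathcal L\Pi=Q_{ijkl}\nabla_i\nabla_l\Pi_{jk}$.
Since $Q$ is antisymmetric in $ij$ and in $kl$,
\[
\mathcal L\Pi_u=Q_{ijkl}\nabla_i\langle\omega_{jl},\omega_k\rangle
=-q(\nabla du,\nabla du)+\tfrac12Q_{ijkl}
\langle[\nabla_i,\nabla_j]\omega_l,\omega_k\rangle .
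\]
The curvature of $\hat X$ contributes nothing to the last term, because
its curvature operator vanishes on $\fk^\perp$. The curvature of the target
contributes $2\sum_A\langle\mathcal R\xi_A,\xi_A\rangle\le0$, where
$\xi_A=\sum_{i<j}A_{ij}\,\omega_i\wedge\omega_j$. By Lemma \ref{l:algebra},
\begin{equation}\label{e:pointwise}
c_0|\nabla du|^2\le-\mathcal L\Pi_u+|\tau(u)|^2 .
\end{equation}

For buildings we need the regularity theorem of Gromov and Schoen
\cite[Theorem 6.4]{GS}. Let $v$ be harmonic from a domain with a smooth
metric to a building. Outside a closed set $\mathcal S$ of Hausdorff
codimension at least two, $v$ maps locally into an apartment. On each
compact subdomain there are Lipschitz functions $0\le\psi_i\le1$ which
vanish near $\mathcal S$, tend to $1$ off $\mathcal S$, and satisfy
$\int|\nabla dv||\nabla\psi_i|\to0$.

\begin{lemma}\label{l:removal}
For such a map, $\nabla dv\in L^2_\loc$ and $\Pi_v\in W^{1,2}_\loc$. Let $P$ be
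a linear second order operator with smooth coefficients, from symmetric
tensors to functions. If $P\Pi_v$, computed pointwise off $\mathcal S$, is
locally integrable on the whole domain, then it equals the distribution
$P\Pi_v$.
\end{lemma}

\begin{proof}
Off $\mathcal S$ the Eells--Sampson formula gives
$|\nabla dv|^2\le\frac12\Delta|dv|^2+C$ locally. Multiply by
$\chi^2\psi_i$, with $\chi$ a cutoff, and integrate by parts. The term with
$\nabla\psi_i$ tends to zero, and the term with $\nabla\chi$ is absorbed by
Cauchy--Schwarz. So $\nabla dv\in L^2_\loc$. Almost every coordinate line
misses $\mathcal S$, so $\Pi_v\in W^{1,2}_\loc$.

Write $P\Pi_v=\dv W+P'\Pi_v$, with $W$ linear in $\nabla\Pi_v$ and $P'$ of
first order. Only $\dv W$ needs attention. Locally $|W|\le C|\nabla dv|$, so
testing against $\chi\psi_i$ and letting $i\to\infty$ shows that its
pointwise and distributional values agree.
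\end{proof}

For a harmonic map $u$ into $Y$, put $\beta_u=|\nabla du|$ in cases (a) and
(b), and $\beta_u=\bigl|\nabla|du|\bigr|$ in case (c). By Kato's inequality,
$\bigl|\nabla|du|\bigr|\le\beta_u$ in every case. We write $d^Xu$ for the
part of $du$ tangent to $X$.

\begin{proposition}\label{p:bochner}
Let $u$ be harmonic from an open subset of $\hat X$ to $Y$. Then
$|du|\in W^{1,2}_\loc$, and for smooth compactly supported $\chi\geq0$,
\begin{equation}\label{e:weak}
c_0\int\chi\,\beta_u^2\le-\int q(\nabla^2\chi,\Pi_u).
\end{equation}
In case (b) we also have
\begin{equation}\label{e:ES}
\int\chi\,|d^Xu|^2=2\int\chi\,\beta_u^2-\int\Delta\chi\,|du|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Case (a) follows from \eqref{e:pointwise}. Case (b) follows from
\eqref{e:pointwise}, the Eells--Sampson formula with $\Ric_X=-\frac12$, and
Lemma \ref{l:removal}.

In case (c) we may assume that $\chi$ is supported inside a small ball $B$
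on which $u=(h,v)$ is minimizing, with $u$ Lipschitz near $\bar B$. We have
$\Pi_u=dh^2+f(h)^2\Pi_v$. Hence $v$ minimizes $\int_Bf(h)^2|dv|^2$ for its
boundary values, and $\Delta h=f(h)f'(h)|dv|^2$. The right side is bounded,
so $h\in W^{2,p}(B)$ for a fixed $p>\dim\hat X$.

Choose smooth $h_n\to h$ in $W^{2,p}(B)$, hence in $C^1$. Let $v_n$ minimize
$\int_Bf(h_n)^2|dv_n|^2$ with the boundary values of $v$. As
$\dim\hat X>2$, the map $v_n$ is harmonic for a smooth conformal metric, so
Lemma \ref{l:removal} applies to it.

We claim that $\Pi_{v_n}\to\Pi_v$ in $L^2_\loc$. Since
$f(h_n)/f(h)\to1$ uniformly, $(v_n)$ is a minimizing sequence for the
weight $f(h)^2$. The midpoint $w$ of $v$ and $v_n$ satisfies
$|dw(\xi)|\le\frac12(|dv(\xi)|+|dv_n(\xi)|)$ for each vector field $\xi$.
Square, sum over an orthonormal frame, and use the minimality of $v$. This
gives $|dv_n(e_i)|\to|dv(e_i)|$ in $L^2(B)$ for every frame. By
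polarization, $\Pi_{v_n}\to\Pi_v$ in $L^1(B)$.

Next put $\ell_n=\log f(h_n)^2$ and $w_n=|dv_n|^2$. Off the singular set,
$\tau(v_n)=-dv_n(\nabla\ell_n)$, and so
\[
\Delta w_n+\langle\nabla\ell_n,\nabla w_n\rangle
=2|\nabla dv_n|^2+2\langle\Ric-\nabla^2\ell_n,\Pi_{v_n}\rangle
\geq-C(1+|\nabla^2\ell_n|)\,w_n .
\]
By Lemma \ref{l:removal} this holds weakly on $B$. The functions $\ell_n$
are bounded in $W^{2,p}$ and the $w_n$ are bounded in $L^1$. The local
boundedness theorem for subsolutions \cite[Theorem 4.1]{HL} therefore
bounds $w_n$ on compact sets, uniformly in $n$. The claim follows.

Off the singular set, $u_n=(h_n,v_n)$ maps locally into a manifold
$\R\times_f\R^r$ of type (a), and
\[
\tau(u_n)=\bigl(\Delta h_n-f(h_n)f'(h_n)|dv_n|^2\bigr)\partial_h .
\]
By the claim this tends to zero in $L^2_\loc$. The pointwise value of
$\mathcal L\Pi_{u_n}$ is quadratic in $\nabla du_n$ up to locally bounded
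terms, so it is locally integrable. Lemma \ref{l:removal} and
\eqref{e:pointwise} give $|du_n|\in W^{1,2}_\loc$ and
\[
c_0\int\chi\bigl|\nabla|du_n|\bigr|^2\le
-\int q(\nabla^2\chi,\Pi_{u_n})+\int\chi|\tau(u_n)|^2 .
\]
Now \eqref{e:weak} follows by weak lower semicontinuity.
\end{proof}

\subsection{Harmonic maps on a cylinder}\label{ss:cylinder}

In this subsection and the next, constants $C$ depend only on $G$, $\G$
and choices fixed once for $\G$. They do not depend on the target or on
the cocycle.

Give $\cM=\G\backslash(X\times S)$ its natural probability measure, and
scale the volume on $X$ accordingly. We write $\|\cdot\|$ for the $L^2$ norm
on $\cM$ or on $S$. Derivatives are always taken with $s$ fixed. Choose
$0\le\rho\in C_c^\infty(X)$ with $\sum_\g\rho(\g\inv x)=1$ and $\rho(o)=1$.
For an integrable invariant function $F$, and an integrable invariant
tensor $W$, unfolding gives
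\begin{equation}\label{e:unfold}
\int_\cM F=\int_S\int_X\rho F,\qquad
\int_S\int_X\langle\nabla^j\rho,W\rangle=0\quad(j\geq1).
\end{equation}
In particular, an integrable divergence of an integrable invariant vector
field has integral zero over $\cM$.

Property $(T)$ and ergodicity give, for $\zeta\in L^2(S)$ with mean $\bar\zeta$,
\begin{equation}\label{e:gap}
\|\zeta-\bar\zeta\|^2\le C\sum_{\g\in\Sigma}\|\zeta\circ\g-\zeta\|^2 .
\end{equation}
If $\zeta$ vanishes on a set of measure at least $\frac12$, then
$\bar\zeta$ may be omitted. If $J$ is a point or an interval of length $2$,
we also have
\begin{equation}\label{e:poincare}
\|F-\bar F\|_{L^2(\cM\times J)}\le C\|\nabla F\|_{L^2(\cM\times J)} .
\end{equation}
To see this, let $\zeta(s)$ be the mean of $F$ over
$B\times J\times\{s\}$, where $B$ is a ball containing a fundamental domain.
The Poincar\'e inequality on a larger ball bounds $F-\zeta$ and
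$\zeta\circ\g-\zeta$ in $L^2$ by $C\|\nabla F\|$. Then apply \eqref{e:gap}.

Let $Y$ be of type (a), (b) or (c), and let $\alpha$ be a cocycle into
$\Isom(Y)$. For an equivariant $u$ with $u^s\in W^{1,2}_\loc$, let
$E(u)=\|du\|^2$. Let $\Einf$ be the infimum of $E$. For $\phi:S\to Y$ define
the \emph{displacement}
\[
L_\phi(s)=\max_{\g\in\Sigma}d\bigl(\phi(\g s),\alpha(\g,s)\phi(s)\bigr).
\]

\begin{lemma}\label{l:extend}
If $L_\phi\in L^2$, there is an equivariant $u_0$ with $u_0(o,s)=\phi(s)$
and $\|\Lip(u_0^s|_B)\|\le C_B\|L_\phi\|$ for each ball $B\subset X$. In
particular $E(u_0)\le C\|L_\phi\|^2$.
\end{lemma}

\begin{proof}
Let $u_0(x,s)$ be the barycenter of the points
$\alpha(\g,\g\inv s)\phi(\g\inv s)$ with weights $\rho(\g\inv x)$. Only
finitely many $\g$ occur for $x\in B$. The distances between the
corresponding points are bounded by sums of translates of $L_\phi$. The
barycenter is $1$-Lipschitz for the $L^1$ Wasserstein distance
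\cite[Theorem 6.3]{St}, and the estimate follows.
\end{proof}

In place of a heat flow we use harmonic extension to a long cylinder.

\begin{proposition}\label{p:cylinder}
Let $u_0$ be equivariant with $E(u_0)\le\Einf+e<\infty$, and let $T\geq1$.
There is an equivariant $u:X\times(0,T)\times S\to Y$ such that almost
every $u^s$ is harmonic and the slices $u_t$ satisfy:
\begin{enumerate}
\item $\int_0^T\bigl(E(u_t)-\Einf+\|\partial_tu\|^2\bigr)dt\le Te$;
\item $\|d(u_t,u_0)\|^2\le T^2e$ for all $t$;
\item $\int_{T/3}^{2T/3}\|\beta_u\|^2dt\le Ce/T$;
\item if $Y$ is a building, $\int_{T/3}^{2T/3}E(u_t)\,dt\le CE(u_0)/T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Minimize $\int_0^T\|du\|^2dt$ among equivariant Sobolev maps on
$X\times(-1,T)\times S$ that equal $u_0$ for $t\le0$. By \eqref{e:mid} and
integration in $t$, a minimizing sequence is Cauchy in $L^2$. Its limit is
a minimizer, by lower semicontinuity and Fatou's lemma.

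On a small ball in $X\times(0,T)$ we can replace each $u^s$ by the solution
of the Dirichlet problem, which depends measurably on $s$, and extend
equivariantly. This cannot lower the energy. Using countably many balls,
we see that almost every $u^s$ is harmonic.

Comparison with the map that equals $u_0$ for all $t$ gives (1). Since
$E(u_t)\geq\Einf$, it also gives $\int_0^T\|\partial_tu\|^2\le Te$, and (2)
follows by Cauchy--Schwarz.

Take $\chi\in C_c^\infty(0,T)$ with $0\le\chi\le1$, $\chi=1$ on the middle
third, and $|\chi''|\le C/T^2$. Apply \eqref{e:weak} with the test function
$\rho(x)\chi(t)$ and integrate over $S$. By \eqref{e:unfold}, the terms
containing derivatives of $\rho$ vanish. By \eqref{e:q},
$q(dt^2,\Pi_u)=-|d^Xu|^2$. Hence
\[
c_0\int\chi\|\beta_u\|^2dt\le\int\chi''E(u_t)\,dt
=\int\chi''\bigl(E(u_t)-\Einf\bigr)dt\le Ce/T .
\]
This is (3). The same test function in \eqref{e:ES}, together with (1) and
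(3) for $e=E(u_0)-\Einf$, gives (4).
\end{proof}

\subsection{Making a cocycle square integrable}\label{ss:integrable}

Let $N$ and $\alpha$ be as in Theorem \ref{t:integrable}. The next lemma is
the heart of the paper. The point is the exponent $3/2$.

\begin{lemma}\label{l:step}
There are constants $C_1\geq2$ and $\delta_*>0$ with the following
property. Suppose that $\phi:S\to N$ and $\epsilon>0$ satisfy
$\|\min(\epsilon L_\phi,1)\|^2\le\delta\le\delta_*$. Then there is
$\phi':S\to N$ with
\begin{gather*}
\|\min(\epsilon L_{\phi'},1)\|^2\le C_1\delta,\qquad
\mu\{\epsilon L_{\phi'}\geq1\}\le C_1\delta^{3/2},\\
\mu\{\epsilon\,d(\phi,\phi')\geq1\}\le\tfrac12 .
\end{gather*}
\end{lemma}

\begin{proof}
\emph{The target.} Choose $R_j\uparrow\infty$, $j\geq3$, with
$\sum j^2\mu\{L_\phi>R_j\}\le\delta$. Fix a smooth convex function
$\theta$ that vanishes on $(-\infty,0]$, is affine on $[1,\infty)$, and has
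$\theta(1)=1$. Put
\[
f(h)=\epsilon\sum_{j\geq3}a_j\theta(h+j),
\]
where $a_3=1$ and the other $a_j$ are positive. If they are small enough,
$f$ is smooth, positive, increasing and convex, and
\[
f(-2)\geq\epsilon,\qquad f(0)\le C\epsilon,\qquad f(-j)\le1/R_j\quad(j\geq3).
\]
Let $Y=\R\times_fN$, with $\Isom(N)$ acting on the second factor. A path in
$\{h\geq-2\}$ has length at least $\epsilon$ times the length of its
projection to $N$.

The distance from $(0,y)$ to $(0,y')$ is at most $C\epsilon\,d(y,y')$. If
$d(y,y')\le R_j$, it is also at most $2j+1$, as one sees by crossing at
height $-j$. So the displacement of $(0,\phi):S\to Y$ is at most
$C\min(\epsilon L_\phi,1)$ where $L_\phi\le R_3$, and at most $2j+3$ where
$R_j<L_\phi\le R_{j+1}$. Its squared norm is therefore at most $C\delta$.
Let $u_0$ be the extension of $(0,\phi)$ given by Lemma \ref{l:extend}.
Then $E(u_0)\le C\delta$.

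\emph{The energy density is nearly constant.} Apply Proposition
\ref{p:cylinder} with $T=\delta^{-1/4}$ and $e=E(u_0)$. By (1) and (3), the
middle third contains an interval $J$ of length $2$ with
\[
\int_J\|du\|^2\le C\delta,\qquad
\int_J\bigl\|\nabla|du|\bigr\|^2\le C\delta/T^2=C\delta^{3/2}.
\]
By \eqref{e:poincare} there is a number $a\le C\delta^{1/2}$ with
$\int_J\bigl\||du|-a\bigr\|^2\le C\delta^{3/2}$.

Let $t$ be the midpoint of $J$. Fix a ball $B$ about $o$ containing
$\Sigma o$ and the support of $\rho$, and let
$m(s)=\operatorname{diam}(B)\Lip(u_t^s|_B)$. The interior Lipschitz
estimate bounds $m(s)$ by a constant times the $L^2$ norm of $|du^s|$ on
$B'\times J$, for a slightly larger ball $B'$. Hence
\begin{equation}\label{e:m}
m\le C\delta^{1/2}+b,\qquad\text{where }\|b\|^2\le C\delta^{3/2}.
\end{equation}
In particular $\|m\|^2\le C\delta$ and, for small $\delta_*$,
$\mu\{m\geq1\}\le C\delta^{3/2}$.

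\emph{The new section.} Write $u_t(o,s)=(\eta(s),\phi'(s))$. Let $r(s)$ be
the distance from this point to $(0,\phi(s))=u_0(o,s)$. Then
\[
r(s)\le m(s)+C\Lip(u_0^s|_B)+\int_X\rho\,d(u_t^s,u_0^s),
\]
so $\|r\|^2\le CT^2\delta=C\delta^{1/2}$ by (2). Where $r<1$, the geodesic
between the two points stays in $\{h>-1\}$, and so
$\epsilon\,d(\phi,\phi')<1$. This proves the third assertion.

By equivariance,
$u_t(\g\inv o,s)=(\eta(\g s),\alpha(\g,s)\inv\phi'(\g s))$. For
$\g\in\Sigma$, this point is joined to $u_t(o,s)$ by a path of length at
most $m(s)$. Therefore $|\eta(\g s)-\eta(s)|\le m(s)$, and
\begin{equation}\label{e:good}
\epsilon L_{\phi'}\le m<1\qquad\text{on }\{\eta\geq-1\}\cap\{m<1\}.
\end{equation}

It remains to bound $\mu\{\eta<-1\}$. Let $\zeta=\max(-\frac12-\eta,0)$ and
$A=\{\zeta>0\}$. Since $|\eta|\le r$, we have $\zeta\in L^2$ and
$\mu(A)\le C\delta^{1/2}\le\frac12$. For $\g\in\Sigma$, the function
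$|\zeta\circ\g-\zeta|$ is at most $m$ and vanishes outside $\Sigma A$. By
\eqref{e:gap} and \eqref{e:m},
\[
\mu\{\eta<-1\}\le4\|\zeta\|^2\le C\int_{\Sigma A}m^2
\le C\bigl(\delta\mu(A)+\|b\|^2\bigr)\le C\delta^{3/2}.
\]
So \eqref{e:good} holds outside a set of measure $C\delta^{3/2}$. This gives
the first two assertions.
\end{proof}

The sections obtained by iterating the lemma need not converge. We will
instead patch them together.

\begin{proof}[Proof of Theorem \ref{t:integrable}]
Take $\delta_0\le\delta_*$ with $2C_1\delta_0^{2/5}\le1$, and put
$\delta_{n+1}=\delta_n^{11/10}$. Take any $\phi_0$. By dominated convergence
there is $\ell_0$ with $\|\min(L_{\phi_0}/\ell_0,1)\|^2\le\delta_0$. Define
\[
\ell_n^2=\ell_0^2\,(2C_1)^n\,\delta_0/\delta_n ,
\]
so that $\ell_{n+1}\geq2\ell_n$. We construct $\phi_n$, with displacement
$L_n$, satisfying $\|\min(L_n/\ell_n,1)\|^2\le\delta_n$. Given $\phi_n$, let
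$\phi_{n+1}$ be obtained from Lemma \ref{l:step} with $\epsilon=1/\ell_n$
and $\delta=\delta_n$. Then
\[
\|\min(L_{n+1}/\ell_{n+1},1)\|^2\le
(\ell_n/\ell_{n+1})^2C_1\delta_n+C_1\delta_n^{3/2}\le\delta_{n+1},
\]
so the induction continues. With $r_n=d(\phi_n,\phi_{n+1})$, the lemma also gives
\[
\mu\{L_{n+1}\geq\ell_n\}\le C_1\delta_n^{3/2},\qquad
\mu\{r_n>\ell_n\}\le\tfrac12 .
\]

We improve the last bound. Fix $n\geq1$. For $\g\in\Sigma$ we have
$|r_n\circ\g-r_n|\le L_n+L_{n+1}$, which is at most $2\ell_n$ outside a set
$B_n$ of measure at most $2C_1\delta_{n-1}^{3/2}$. Let
$A_j=\{r_n>(2j+1)\ell_n\}$ and $p_j=\mu(A_j)$. If
$s\in A_{j+1}\setminus B_n$ and $\g s\notin A_{j+1}$, then
$\g s\in A_j\setminus A_{j+1}$. Applying \eqref{e:gap} to the indicator
function of $A_{j+1}$ gives
\[
p_{j+1}\le C\bigl(p_j-p_{j+1}+\mu(B_n)\bigr).
\]
Hence $p_j\le(C/(C+1))^j+C\mu(B_n)$. So for
$\lambda_n=C_2\ell_n\log(1/\delta_n)$, with $C_2$ large, the set
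\[
\Omega_n=\{r_n>\lambda_n\}\cup\{L_n>\lambda_n\}
\]
has measure at most $C\delta_{n-1}^{3/2}$.

By Borel--Cantelli, for almost every $s$ there is a least $n(s)\geq1$ such
that $s\notin\Omega_j$ for all $j\geq n(s)$. Define $\phi(s)=\phi_{n(s)}(s)$,
and let $n^*(s)=\max_{\g\in\Sigma}n(\g s)$. If $n^*(s)=n$, we compare $\phi$
with $\phi_n$ at $s$ and at $\g s$, and find
\[
L_\phi(s)\le\lambda_n+2\sum_{j<n}\lambda_j\le3\lambda_n .
\]
If moreover $n\geq2$, then $s\in\Sigma\Omega_{n-1}$. Therefore
\[
\|L_\phi\|^2\le9\lambda_1^2+C\sum_{n\geq2}\lambda_n^2\,\delta_{n-2}^{3/2}.
\]
The $n$th term is a constant times
$(2C_1)^n\log^2(1/\delta_n)\,\delta_n\inv\delta_{n-2}^{3/2}$. Since
$\delta_n=\delta_{n-2}^{1.21}$ and $\delta_n$ decays doubly exponentially,
the series converges. As $\Sigma$ generates $\G$, the theorem follows.
\end{proof}

\subsection{Convergence to a totally geodesic map}\label{ss:convergence}

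Now let $Y=N$ be as in Theorem \ref{t:existence}. By Theorem
\ref{t:integrable} and Lemma \ref{l:extend}, $\Einf<\infty$. We must prevent
a minimizing sequence from escaping to infinity. We do this with a
\L ojasiewicz inequality, in the spirit of Simon \cite{Si}. Constants may
now depend on $N$ and on the energy bound $E_1$ below.

\begin{lemma}\label{l:loj}
Let $N$ be a symmetric space as in Theorem \ref{t:existence}. There is a
finite set $\mathcal E\subset\R$ with the following property. For each $E_1$
there are $p\in(1,2]$ and $C$ such that
\[
\dist(E(u),\mathcal E)\le C\|\nabla du\|^p
\]
whenever $u:X\times S\to N$ is equivariant, almost every $u^s$ is smooth,
$E(u)\le E_1$ and $\|\nabla du\|\le1$.
\end{lemma}

\begin{proof}
Fix $y\in N$. On $\Hom(\fp,T_yN)$ consider the polynomial
\[
\psi(\omega)=\langle R^N(\omega_i,\omega_j)\omega_i,\omega_j\rangle-|\omega|^2,
\qquad R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]} .
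\]
It is invariant under $O(\fp)\times\Isom(N)_y$, which contains the holonomy
groups. Its set $\mathcal V$ of critical values is finite, and we put
$\mathcal E=-2\mathcal V$. Euler's identity gives
\begin{equation}\label{e:euler}
\langle\grad\psi(\omega),\omega\rangle=4\psi(\omega)+2|\omega|^2 .
\end{equation}

Now let $\omega=du$ and $\sigma=\|\nabla du\|$. The Ricci identity, with
$\Ric_X=-\frac12$, reads
$[\nabla_i,\nabla_j]\omega_i=\frac14(\grad\psi(\omega))_j$. Let $F$ be a
smooth, compactly supported, equivariant self-map of $\Hom(\fp,T_yN)$. The
vector field with components
$\langle\omega_{ij},F_j(\omega)\rangle-\langle\omega_{jj},F_i(\omega)\rangle$
has divergence
$\frac14\langle\grad\psi(\omega),F(\omega)\rangle+O(|\nabla\omega|^2)$. By
\eqref{e:unfold},
\begin{equation}\label{e:F}
\Bigl|\int_\cM\langle\grad\psi(\omega),F(\omega)\rangle\Bigr|\le C_F\,\sigma^2 .
\end{equation}

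Put $R=\sqrt{E_1}+1$. By Kato's inequality and \eqref{e:poincare},
$|\omega|$ is within $C\sigma$ in $L^2$ of its mean, which is at most $R-1$.
Hence
\[
\int_{\{|\omega|>R\}}(1+|\omega|^2)\le C\sigma^2 .
\]
Let $\kappa(\omega)\geq0$ be a radial cutoff that equals $1$ for
$|\omega|\le R$, and let $\Psi=\kappa(\omega)\psi(\omega)$, a bounded function
on $\cM$. Taking $F=\kappa\,\omega$ in \eqref{e:F} and using \eqref{e:euler} gives
\[
E(u)=-2\bar\Psi+O(\sigma^2).
\]
Taking $F=\kappa\grad\psi$ gives $\int\kappa|\grad\psi(\omega)|^2\le C\sigma^2$.

By the \L ojasiewicz gradient inequality \cite{Lo} and compactness, there is
$p\in(1,2]$ with $\dist(\psi,\mathcal V)\le C|\grad\psi|^p$ on
$\{|\omega|\le R\}$. By H\"older's inequality,
\[
\int_\cM\dist(\Psi,\mathcal V)\le C\sigma^p .
\]
Also $\|\Psi-\bar\Psi\|\le C\sigma$ by \eqref{e:poincare}. So $\bar\Psi$ is
within $C\sigma$ of a point $\psi_0\in\mathcal V$. We may assume that $\sigma$
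is small. Then, by Chebyshev's inequality, $\psi_0$ is the point of
$\mathcal V$ nearest to $\Psi$ outside a set of measure $C\sigma^2$. Hence
$|\bar\Psi-\psi_0|\le C\sigma^p$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:existence}]
By Lemma \ref{l:reduction} we may take $D=\G$.

Suppose that $N$ is a building. For a fixed large $T$, parts (2) and (4) of
Proposition \ref{p:cylinder} replace any finite energy map $u_0$ by a slice
$u_t$ with $E(u_t)\le\frac12E(u_0)$ and $\|d(u_t,u_0)\|^2\le T^2E(u_0)$.
Iterating gives a sequence that is Cauchy in $L^2$. Its limit has energy
zero, so almost every $u^s$ is constant.

Suppose that $N$ is a symmetric space, and let $E(u_0)\le\Einf+e$ with $e>0$
small. For any $T\geq1$, Proposition \ref{p:cylinder} provides a slice with
\[
E(u_t)\le\Einf+Ce,\qquad\|\nabla du_t\|^2\le Ce/T^2,\qquad
\|d(u_t,u_0)\|\le Te^{1/2}.
\]
Apply Lemma \ref{l:loj} with $E_1=\Einf+1$. Letting $e\to0$ shows that
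$\Einf\in\mathcal E$. As $\mathcal E$ is finite, $\Einf$ is the point of
$\mathcal E$ nearest to $E(u_t)$ once $e$ is small. Thus
\[
E(u_t)-\Einf\le C(e/T^2)^{p/2}.
\]
Choose $T=Ae^{1/2-1/p}$, with $A$ a large constant. Then
\[
E(u_t)\le\Einf+e/2,\qquad\|d(u_t,u_0)\|\le Ae^{1-1/p}.
\]
Repeat with $e/2,e/4,\dots$. Since $p>1$, the distances are summable. The
maps therefore converge in $L^2$ to an equivariant map $u_\infty$, and
$E(u_\infty)=\Einf$ by lower semicontinuity. Finally apply Proposition
\ref{p:cylinder} to $u_\infty$ with $e=0$. By (2) every slice equals
$u_\infty$, and by (3) $\nabla du_\infty=0$. So almost every $u_\infty^s$ is
totally geodesic.
\end{proof}

\begin{thebibliography}{FMW}

\bibitem[AS]{AS} S.~Adams and R.~Spatzier, Kazhdan groups, cocycles and
trees, \emph{Amer. J. Math.} 112 (1990).

\bibitem[AB]{AB} S.~Alexander and R.~Bishop, Warped products of Hadamard
spaces, \emph{Manuscripta Math.} 96 (1998).

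\bibitem[AT]{AT} L.~Ambrosio and V.~Tortorelli, Approximation of functionals
depending on jumps by elliptic functionals via $\Gamma$-convergence,
\emph{Comm. Pure Appl. Math.} 43 (1990).

\bibitem[BFS]{BFS} U.~Bader, A.~Furman and R.~Sauer, Integrable measure
equivalence and rigidity of hyperbolic lattices, \emph{Invent. Math.} 194
(2013); arXiv:1006.5193.

\bibitem[BDM]{BDM} C.~Breiner, B.~Dees and C.~Mese, Harmonic maps into
Euclidean buildings and non-Archimedean superrigidity, arXiv:2408.02783.

\bibitem[Co]{Co} K.~Corlette, Archimedean superrigidity and hyperbolic
geometry, \emph{Ann. of Math.} 135 (1992).

\bibitem[CZ]{CZ} K.~Corlette and R.~Zimmer, Superrigidity for cocycles and
hyperbolic geometry, \emph{Internat. J. Math.} 5 (1994).

\bibitem[FH]{FH} D.~Fisher and T.~Hitchman, Cocycle superrigidity and
harmonic maps with infinite-dimensional targets, \emph{Int. Math. Res. Not.}
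(2006); arXiv:math/0511666.

\bibitem[FM]{FM} D.~Fisher and G.~Margulis, Local rigidity for cocycles,
\emph{Surveys in Differential Geometry} 8 (2003).

\bibitem[FMW]{FMW} D.~Fisher, D.~Witte Morris and K.~Whyte, Nonergodic
actions, cocycles and superrigidity, \emph{New York J. Math.} 10 (2004).

\bibitem[Fu]{Fu} A.~Furman, Gromov's measure equivalence and rigidity of
higher rank lattices, \emph{Ann. of Math.} 150 (1999).

\bibitem[GS]{GS} M.~Gromov and R.~Schoen, Harmonic maps into singular spaces
and $p$-adic superrigidity for lattices in groups of rank one,
\emph{Publ. Math. IH\'ES} 76 (1992).

\bibitem[HL]{HL} Q.~Han and F.~Lin, \emph{Elliptic partial differential
equations}, 2nd ed., Courant Lecture Notes 1, 2011.

\bibitem[JY]{JY} J.~Jost and S.-T.~Yau, Harmonic maps and superrigidity,
\emph{Proc. Sympos. Pure Math.} 54, Part 1 (1993).

\bibitem[KS1]{KS1} N.~Korevaar and R.~Schoen, Sobolev spaces and harmonic
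maps for metric space targets, \emph{Comm. Anal. Geom.} 1 (1993).

\bibitem[KS3]{KS3} N.~Korevaar and R.~Schoen, Global existence theorems for
harmonic maps: finite rank spaces and an approach to rigidity for smooth
actions, preprint.

\bibitem[Lo]{Lo} S.~\L ojasiewicz, \emph{Ensembles semi-analytiques},
IH\'ES notes, 1965.

\bibitem[Ma]{Ma} Y.~Matsushima, On the first Betti number of compact quotient
spaces of higher-dimensional symmetric spaces, \emph{Ann. of Math.} 75 (1962).

\bibitem[MSY]{MSY} N.~Mok, Y.-T.~Siu and S.-K.~Yeung, Geometric
superrigidity, \emph{Invent. Math.} 113 (1993).

\bibitem[Si]{Si} L.~Simon, Asymptotics for a class of non-linear evolution
equations, with applications to geometric problems, \emph{Ann. of Math.} 118
(1983).

\bibitem[St]{St} K.-T.~Sturm, Probability measures on metric spaces of
nonpositive curvature, \emph{Contemp. Math.} 338 (2003).

\bibitem[Z1]{Z1} R.~Zimmer, Strong rigidity for ergodic actions of semisimple
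Lie groups, \emph{Ann. of Math.} 112 (1980).

\bibitem[Z2]{Z2} R.~Zimmer, \emph{Ergodic theory and semisimple groups},
Birkh\"auser, 1984.

\bibitem[Z3]{Z3} R.~Zimmer, On the algebraic hull of an automorphism group of
a principal bundle, \emph{Comment. Math. Helv.} 65 (1990).

\end{thebibliography}

\end{document}
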